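\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Blow-up in a domain with one singular point]{Finite-time blow-up for the unforced Navier--Stokes equations in a domain with one singular boundary point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q30, 35B44; Secondary: 35B25, 76A20}
\keywords{Navier--Stokes equations, blow-up, slip boundary conditions, thin-film limit, dyadic model}

\begin{abstract}
We construct a bounded domain in $\R^3$, smooth except at one boundary point, in which the Navier--Stokes equations with the perfect slip boundary conditions and no external force are well posed in $H^1$ locally but not globally in time.
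The strong solution blows up for an open set of initial data, which contains smooth fields vanishing near the singular point.
The blow-up takes place exactly at Leray's self-similar rate.
The domain is a chain of shrinking spheroids joined by curved thin films.
The thin-film limit turns each film into a transmission belt and reduces the equations, uniformly over infinitely many scales, to a dyadic model with a stable cascade.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem settings}
For a bounded domain $\Omega$ in $\R^3$ with unit outward normal $n$ we study
\begin{align} \label{E:NS}
  \left\{
  \begin{alignedat}{2}
    \partial_tu+(u\cdot\nabla)u-\Delta u+\nabla p &= 0, \quad \dv u = 0 &\quad &\text{in } \Omega\times(0,T), \\
    u\cdot n &= 0, \quad [D(u)n]_{\tan} = 0 &\quad &\text{on } \partial\Omega\times(0,T), \\
    u|_{t=0} &= u_0 &\quad &\text{in } \Omega,
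  \end{alignedat}
  \right.
\end{align}
where $D(u)$ is the symmetric part of $\nabla u$.
The walls are at rest and no force acts on the fluid.

The local theory of strong solutions to \eqref{E:NS} uses only the Korn and Sobolev inequalities, and it does not require a smooth boundary.
If a strong solution ceases to exist at a finite time $T$, then
\begin{align} \label{E:Leray}
  \|D(u(t))\|_{L^2(\Omega)}^2 \geq c(T-t)^{-1/2}.
\end{align}
Leray \cite{Le34} found this bound in the whole space.
He asked whether such a time can occur, and proposed self-similar solutions, for which the two sides of \eqref{E:Leray} are comparable.
We consider his question in the class of domains where the local theory holds: is there a domain in which a viscous fluid, left to itself, develops a singularity?

\subsection{Outline of main results}
We show that the answer is yes.
There is a domain, smooth except at one point, in which an open set of initial data leads to blow-up, and \eqref{E:Leray} is then sharp up to a constant (Theorem \ref{T:Main}).
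Truncations of this domain are smooth and satisfy the Korn and Sobolev inequalities uniformly, while a fixed smooth initial velocity produces arbitrarily large enstrophy in them within a bounded time (Theorem \ref{T:Smooth}).
The singular point and the slip conditions are both essential to the proof.
We do not obtain blow-up in a smooth domain or in $\R^3$.

\subsection{Main ideas and outline of the proofs}
Our starting point is the thin-film limit of Miura \cite{Miu20}.
Under the slip conditions, the average across a curved thin film is governed by the form $\int_\Sigma g|D_\Sigma(v)|^2$ on solenoidal fields of the limit surface $\Sigma$.
Here $g$ is the relative thickness and $D_\Sigma$ is the surface strain rate.
This form is intrinsic and vanishes on Killing fields.
In \cite{Miu20} the surface is given and the limit is identified.
We instead choose the surface so as to obtain a prescribed limit.

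A rigid rotation of the fluid in a ball dissipates no energy.
If the ball is stretched slightly into a spheroid, the rotation precesses like a symmetric top, which provides a quadratic nonlinearity.
Next take a narrow torus $\Sigma$ that touches two balls along small caps, and open a thin film on $\Sigma$ into the balls through these caps.
The flow along the torus is almost a Killing field, so the film acts as a belt.
In the thin-film limit it adds to the dissipation the square of a linear form in the two angular velocities, and we can choose this form freely.

We arrange spheroids of radii $\lambda^{-n}$ along a ray and join them by belts so that the limit is
\begin{align} \label{E:Model}
  \dot X_n = \lambda^{2n}\bigl\{(X_{n-1}-1)X_n+\varepsilon X_{n-1}^2-\lambda X_{n+1}(X_{n+1}+\varepsilon X_n)\bigr\}.
\end{align}
This system has the scaling and the energy identity of the three-dimensional Navier--Stokes equations.
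For large $\lambda$ and $\varepsilon=e^{-\lambda^2/2}$, each mode destabilizes the next one after a delay, and the size of the active mode follows a one-dimensional map with a trapping interval.
Hence the cascade reaches $n=\infty$ in finite time, and it tolerates small errors at every step.

The remaining difficulty is that there is no spectral gap, since the slow modes of a small spheroid are faster than the fast modes of a large one.
We therefore compare the two problems through their bilinear and trilinear forms, in a way that is invariant under scaling.
One choice of the film thickness then works at all scales.

\subsection{Literature overview}
Strong solutions in rough domains are constructed, under the no-slip condition, in \cite{Mo06} and the references therein.
In $\R^3$, Leray's self-similar ansatz was excluded in \cite{NRS96,Ts98}, and blow-up at the self-similar rate was excluded for axisymmetric flows in \cite{KNSS09}.
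For the Euler equations, singular boundaries were used to produce blow-up in \cite{KZ15,EJ19}.
For viscous flows, the closest result we know is \cite{LPY24}, where unbounded solutions with a slip-type condition are constructed in a cusp domain with the help of a singular force.
Singularities driven by a force, smooth or not, are a different question from ours.
We know of no earlier example of finite-time blow-up of a strong solution to the unforced equations in a fixed domain.

Our strategy owes much to Tao \cite{Ta16}.
He proved blow-up for an averaged Navier--Stokes equation by embedding in it a quadratic circuit with delays, and he suggested building such a circuit from the true equations.
Here the equations are the true ones and the circuit is built from the walls.
System \eqref{E:Model} combines the nonlinearities of Obukhov and of Katz and Pavlovi\'c; see \cite{KP05,KZ05}.
The viscous Katz--Pavlovi\'c model blows up under weak dissipation \cite{Ch08}, but with ratio two its positive solutions are regular at the three-dimensional scaling \cite{BMR11}.
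An Obukhov model with widely separated scales was used by Palasek \cite{Pa24} to prove nonuniqueness.
The relation between flows in ellipsoids and tops goes back to Poincar\'e \cite{Po10}.
For Korn's inequality in curved thin domains see \cite{LM11}, and for the convergence of viscous forms in thin shells see also \cite{WB26}.

\subsection{Organization of this paper}
Section \ref{S:Main} states the results.
Section \ref{S:Pre} contains a perturbation lemma and estimates on a thin film.
We study the cascade in Section \ref{S:Cas} and the belts in Section \ref{S:Belt}.
In Section \ref{S:TF} we construct the domain, pass to the thin-film limit, and prove the theorems.

\section{Main results} \label{S:Main}
Let $\Omega$ be a bounded connected open set in $\R^3$ whose boundary is of class $C^\infty$ away from the origin.
We set
\begin{align*}
  \mathcal{V}(\Omega) := \{u\in H^1(\Omega)^3 \mid \dv u=0 \text{ in }\Omega,\ u\cdot n=0 \text{ on }\partial\Omega\setminus\{0\}\}
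\end{align*}
and consider domains for which
\begin{align} \label{E:KS}
  \|u\|_{H^1(\Omega)}+\|u\|_{L^6(\Omega)} \leq C_\Omega\|D(u)\|_{L^2(\Omega)}, \quad u\in\mathcal{V}(\Omega).
\end{align}
A strong solution to \eqref{E:NS} is a function $u\in C([0,T);\mathcal{V}(\Omega))$ with $u(0)=u_0$ and
\begin{align*}
  \frac{d}{dt}\int_\Omega u\cdot\varphi\,dx+2\int_\Omega D(u):D(\varphi)\,dx+\int_\Omega(u\cdot\nabla)u\cdot\varphi\,dx = 0, \quad \varphi\in\mathcal{V}(\Omega).
\end{align*}
Under \eqref{E:KS} each $u_0\in\mathcal{V}(\Omega)$ has a unique maximal strong solution, and \eqref{E:Leray} holds if its lifespan $T$ is finite (Lemma \ref{L:Pert}).

\begin{theorem} \label{T:Main}
There exist a bounded connected open set $\Omega\subset\R^3$, a nonempty open subset $\mathcal{U}$ of $\mathcal{V}(\Omega)$, and constants $\lambda>1$ and $c,C>0$ with the following properties.
\begin{itemize}
  \item[(a)] The boundary of $\Omega$ is of class $C^\infty$ except at the origin, and \eqref{E:KS} holds.
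  \item[(b)] The set $\mathcal{U}$ contains fields that are smooth on $\overline{\Omega}$ and vanish near the origin.
  \item[(c)] For each $u_0\in\mathcal{U}$ the strong solution to \eqref{E:NS} has a finite lifespan $T$, and
  \begin{align*}
    c(T-t)^{-1/2} \leq \|D(u(t))\|_{L^2(\Omega)}^2 \leq C(T-t)^{-1/2}, \quad 0\leq t<T.
  \end{align*}
  \item[(d)] There are times $t_n$ with $c\lambda^{-2n}\leq T-t_n\leq C\lambda^{-2n}$ and
  \begin{align*}
    \int_{\Omega\cap\{|x|<C\lambda^{-n}\}}|u(x,t_n)|^2\,dx \geq c\lambda^{-n}, \quad n\geq1.
  \end{align*}
\end{itemize}
\end{theorem}

\begin{theorem} \label{T:Smooth}
There are smooth bounded domains $\Omega_N$, $N\geq3$, which agree with $\Omega$ outside the ball $\{|x|\leq C\lambda^{-N}\}$ and satisfy \eqref{E:KS} with a constant independent of $N$, such that the following holds.
If $u_0\in\mathcal{U}$ vanishes near the origin and $N$ is large, then the strong solution in $\Omega_N$ with initial value $u_0$ satisfies $\|D(u(t))\|_{L^2(\Omega_N)}^2\geq c\lambda^N$ at some time $t\leq C$.
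\end{theorem}

Thus in smooth domains there is no a priori enstrophy bound that depends only on the size of the data, the time, the diameter, and the constant in \eqref{E:KS}.

\begin{remark}
The singularity is a nonlinear effect, since $\|D(u)\|_{L^2(\Omega)}$ does not increase along the Stokes flow in the same domain.
At each fixed $t<T$ we have $\int_{\Omega\cap\{|x|<r\}}|u|^2\,dx=o(r^2)$ as $r\to0$ by \eqref{E:KS}, in contrast with (d).
We do not study the pointwise behavior of $u$ at the origin before the time $T$.
\end{remark}

\section{Preliminaries} \label{S:Pre}
We write $c$ and $C$ for positive constants that may change from line to line.

\subsection{Quadratic systems}
A \emph{system} $\mathcal{S}=(V,m,a,b)$ consists of a real Hilbert space $V$ with inner product $a$, a continuous positive definite symmetric form $m$ on $V$, and a trilinear form $b$.
We require that $b$ is symmetric in its first two arguments and that, for some $\beta$,
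\begin{align*}
  |b(u,v,\varphi)| \leq \beta\|u\|_a\|v\|_a\langle\varphi\rangle, \quad \langle\varphi\rangle := \|\varphi\|_m^{1/2}\|\varphi\|_a^{1/2}.
\end{align*}
Here $\|u\|_a^2=a(u)=a(u,u)$, and similarly for $m$.
A solution of $\mathcal{S}$ is a continuous curve in $V$ satisfying
\begin{align*}
  \frac{d}{dt}m(u,\varphi)+a(u,\varphi)+b(u,u,\varphi) = 0, \quad \varphi\in V.
\end{align*}
Another system $\mathcal{S}'=(V,m',a',b')$ is \emph{$\sigma$-close} to $\mathcal{S}$ if
\begin{gather*}
  |m'(u)-m(u)| \leq \sigma m(u), \quad |a'(u)-a(u)| \leq \sigma a(u), \\
  |(b'-b)(u,v,\varphi)| \leq \sigma\|u\|_a\|v\|_a\langle\varphi\rangle.
\end{gather*}

\begin{lemma} \label{L:Pert}
{\rm(i)} Each $u_0\in V$ has a unique maximal solution, and its lifespan is at least $c(\beta\|u_0\|_a)^{-4}$.

{\rm(ii)} For $\beta,R>0$ there are $\sigma_0,C>0$ with the following property.
Let $\ell>0$, and let $u$ solve $\mathcal{S}$ on $[0,\tau]$, where $\tau\leq2\ell^2$ and $\|u\|_a\leq R\ell^{-1/2}$.
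If $\mathcal{S}'$ is $\sigma$-close to $\mathcal{S}$ with $\sigma\leq\sigma_0$, then the solution $u'$ of $\mathcal{S}'$ with $u'(0)=u(0)$ exists on $[0,\tau]$ and $\|u-u'\|_a\leq C\sigma\ell^{-1/2}$.
\end{lemma}

\begin{proof}
Complexify $V$.
For $z\neq0$ with $|\arg z|\leq3\pi/4$ let $\|u\|_z^2:=|z|m(u)+a(u)$, and let $\|\cdot\|_z^\ast$ be the dual norm.
The form $zm+a$ is bounded and coercive for this norm with absolute constants.
Hence its inverse $\mathcal{R}(z)$, and the inverse $\mathcal{R}'(z)$ of $zm'+a'$, satisfy
\begin{align*}
  \|\mathcal{R}(z)f\|_z \leq C\|f\|_z^\ast, \quad \|(\mathcal{R}(z)-\mathcal{R}'(z))f\|_z \leq C\sigma\|f\|_z^\ast
\end{align*}
for $\sigma\leq1/2$.
If $[f]:=\sup|f(\varphi)|/\langle\varphi\rangle$, then $\|f\|_z^\ast\leq|z|^{-1/4}[f]$.
Also,
\begin{align*}
  \mathcal{R}(z)m(u_0,\cdot) = z^{-1}\{u_0-\mathcal{R}(z)a(u_0,\cdot)\}, \quad \|a(u_0,\cdot)\|_z^\ast \leq \|u_0\|_a.
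\end{align*}
Put $\mathcal{E}(t):=(2\pi i)^{-1}\int e^{zt}\mathcal{R}(z)\,dz$, where the contour consists of the rays $\arg z=\pm3\pi/4$ joined by an arc of radius $1/t$.
Then
\begin{gather*}
  \|\mathcal{E}(t)f\|_a \leq Ct^{-3/4}[f], \quad \|(\mathcal{E}(t)-\mathcal{E}'(t))f\|_a \leq C\sigma t^{-3/4}[f], \\
  \|\mathcal{E}(t)m(u_0,\cdot)-\mathcal{E}'(t)m'(u_0,\cdot)\|_a \leq C\sigma\|u_0\|_a.
\end{gather*}
The map $u_0\mapsto\mathcal{E}(t)m(u_0,\cdot)$ is the linear flow, which is a contraction semigroup on $V$.
Solutions are the fixed points of
\begin{align*}
  u(t) = \mathcal{E}(t)m(u_0,\cdot)-\int_0^t\mathcal{E}(t-s)b(u(s),u(s),\cdot)\,ds,
\end{align*}
so (i) follows from the contraction principle.

In (ii) we may take $\ell=1$, since replacing $(m,b,u)$ by $(\ell^{-2}m,\ell^{-1/2}b,\ell^{1/2}u(\ell^2\cdot))$ changes neither $\beta$ nor $\sigma$.
As long as $d:=\|u-u'\|_a\leq1$, we have
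\begin{align*}
  d(t) \leq C\sigma+C\int_0^t(t-s)^{-3/4}d(s)\,ds.
\end{align*}
The singular Gronwall inequality \cite[Lemma 7.1.1]{He81} gives $d\leq C\sigma$, and (i) continues $u'$ up to the time $\tau$.
\end{proof}

\begin{definition}
A system $\mathcal{S}'$ \emph{reduces to $\mathcal{S}$ with error $\sigma$} if there are a linear system $(Q,m_Q,a_Q,0)$ and an isomorphism $V'\cong V\times Q$ under which a positive multiple of $(m',a',b')$ is $\sigma$-close to $(m\oplus m_Q,a\oplus a_Q,b)$.
\end{definition}

A common factor does not change the solutions.
Reductions can be composed: if $\mathcal{S}'$ reduces to $\mathcal{S}$ with error $\sigma/2$, then every system that reduces to $\mathcal{S}'$ with a sufficiently small error reduces to $\mathcal{S}$ with error $\sigma$.
The required smallness depends only on $\sigma$ and the common factor.

\subsection{Curved thin film}
Let $\Sigma$ be a smooth closed connected surface with unit normal $n$.
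As in \cite{Miu20}, let $P=I_3-n\otimes n$ and $W=-\nabla_\Sigma n$, and let $D_\Sigma(v)$ be the symmetric part of $P(\nabla_\Sigma v)P$.
Korn's inequality on $\Sigma$ \cite[Lemma 4.2]{Miu20} bounds $\|\nabla_\Sigma v\|_{L^2}$ by $C(\|D_\Sigma(v)\|_{L^2}+\|v\|_{L^2})$ for tangential $v$.
A Killing field that vanishes on a nonempty open set $O\subset\Sigma$ is zero.
Hence, by compactness,
\begin{align} \label{E:KornS}
  \|v\|_{H^1(\Sigma)} \leq C\bigl(\|D_\Sigma(v)\|_{L^2(\Sigma)}+\|v\|_{L^2(O)}\bigr).
\end{align}

For $x=y+rn(y)$ with $y\in\Sigma$ let $z:=\int_0^r\det(I_3-r'W(y))\,dr'$, so that $dx=d\mathcal{H}^2(y)\,dz$.
Given a constant $g>0$, we define the film
\begin{align*}
  F := \{0<z<g\eta\} = \{y+rn(y) \mid 0<r<h(y)\}.
\end{align*}
Here $\eta>0$ is small and $h=g\eta+O(\eta^2)$ together with its derivatives.
Let $Mu$ be the average of $u$ over $0<r<h(y)$, and let a bar denote the extension that is constant in $r$.

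Suppose that $u\in H^1(F)^3$ is tangent to the face $\{z=g\eta\}$, and put $v:=PMu$.
No condition is imposed on the other face $\Sigma$.
The estimates for the average operators in \cite[Sections 5.1 and 5.2]{Miu20} give
\begin{align} \label{E:Ave}
  \begin{aligned}
    \|v\|_{H^1(\Sigma)} &\leq C\eta^{-1/2}\|u\|_{H^1(F)}, \\
    \|u-\bar v\|_{L^2(F)} &\leq C\eta\|u\|_{H^1(F)}, \\
    \|u-v\|_{L^2(\Sigma)}+\|PM(\nabla u)P-P(\nabla_\Sigma v)P\|_{L^2(\Sigma)} &\leq C\eta^{1/2}\|u\|_{H^1(F)}.
  \end{aligned}
\end{align}
Indeed, integration in $r$ from the upper face gives $\|Mu\cdot n\|_{L^2(\Sigma)}\leq C\eta^{1/2}\|u\|_{H^1(F)}$, and differentiation gives $\nabla_\Sigma Mu=PM(\nabla u)+O(\eta)M(|\nabla u|)$.
The rest follows from Poincar\'e's inequality in $r$.
Stretching $F$ to unit thickness, we also get
\begin{align} \label{E:SobF}
  \|u\|_{L^p(F)} \leq C\eta^{1/p-1/2}\|u\|_{H^1(F)}, \quad 2\leq p\leq6.
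\end{align}

The next lemma is a variant of the uniform Korn inequality of \cite{LM11}.

\begin{lemma} \label{L:KornF}
If $\eta$ is small and $u\in H^1(F)^3$ is tangent to $\{z=g\eta\}$, then
\begin{align*}
  \|u\|_{H^1(F)} \leq C\bigl(\|D(u)\|_{L^2(F)}+\eta^{1/2}\|u\|_{L^2(O)}\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Cover $\Sigma$ by discs of radius $\eta$ with bounded overlap.
Let $Z$ be the part of $F$ over one disc, $Z^+$ its upper face, and $n_0,P_0$ the values of $n,P$ at the center $x_0$ of the disc.
After dilation by $1/\eta$, the set $Z$ is $C^1$-close to a fixed cylinder.
Hence there is a rigid motion $R(x)=R_0+A(x-x_0)$ such that
\begin{align*}
  \|\nabla(u-R)\|_{L^2(Z)}+\eta^{-1}\|u-R\|_{L^2(Z)}+\eta^{-1/2}\|u-R\|_{L^2(Z^+)} \leq C\|D(u)\|_{L^2(Z)}.
\end{align*}
The normal of $Z^+$ is $n_0+O(\eta)$, and $An_0$ is orthogonal to $n_0$.
The boundary condition therefore yields
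\begin{align*}
  c\eta^2|An_0| \leq \|R\cdot n_0\|_{L^2(Z^+)} \leq C\eta^{1/2}\bigl(\|D(u)\|_{L^2(Z)}+\|u\|_{L^2(Z)}\bigr).
\end{align*}
Averaging $\nabla(u-R)$ in $r$, we also have
\begin{align*}
  \eta^{3/2}|P_0AP_0| \leq C\bigl(\|D(u)\|_{L^2(Z)}+\eta^{1/2}\|PM(\nabla u)P\|_{L^2(\mathrm{disc})}+\eta^{5/2}|A|\bigr).
\end{align*}
These two quantities control the skew matrix $A$.
We sum over the discs and use \eqref{E:Ave} to get
\begin{align*}
  \|u\|_{H^1(F)} \leq C\bigl(\|D(u)\|_{L^2(F)}+\eta^{1/2}\|v\|_{H^1(\Sigma)}+\eta\|u\|_{H^1(F)}\bigr).
\end{align*}
By \eqref{E:KornS} and \eqref{E:Ave},
\begin{align*}
  \eta^{1/2}\|v\|_{H^1(\Sigma)} \leq C\bigl(\|D(u)\|_{L^2(F)}+\eta^{1/2}\|u\|_{L^2(O)}+\eta\|u\|_{H^1(F)}\bigr).
\end{align*}
The terms $\eta\|u\|_{H^1(F)}$ are absorbed when $\eta$ is small.
\end{proof}

We also need a version of the impermeable extension of \cite{Miu20}.
The coordinate $z$ allows us to make it exactly solenoidal.

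\begin{lemma} \label{L:Ext}
Let $v\in H^1(\Sigma)^3$ be tangential with $\dv_\Sigma v=0$.
Then there is a solenoidal field $Ev\in H^1(F)^3$, linear in $v$, which is tangent to both faces, equals $v$ on $\Sigma$, and satisfies
\begin{align*}
  |Ev|+|\nabla Ev|+\eta^{-1}\bigl|D(Ev)-\overline{D_\Sigma(v)}\bigr| \leq C\bigl(|\bar v|+|\overline{\nabla_\Sigma v}|\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Let $Ev$ be the field with components $(v(y),0)$ in the coordinates $(y,z)$.
It is solenoidal because $dx=d\mathcal{H}^2\,dz$, and it is tangent to the level sets of $z$.
Explicitly,
\begin{align*}
  Ev = (I_3-rW)v+(v\cdot\nabla_\Sigma r)n, \quad r = r(y,z) = z+O(z^2).
\end{align*}
Thus $\nabla Ev=\nabla_\Sigma v-n\otimes Wv+O(\eta)(|v|+|\nabla_\Sigma v|)$.
Since $\nabla_\Sigma v=P(\nabla_\Sigma v)P+Wv\otimes n$, the terms containing $W$ cancel in the symmetric part.
\end{proof}

\section{A stable cascade} \label{S:Cas}

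\subsection{The dyadic model}
Let $N\in\{3,4,\dots\}\cup\{\infty\}$.
We consider sequences $(X_n)_{0\leq n<N}$, extended by zero to all $n\in\mathbb{Z}$.
Let $\mathcal{S}_0$ be the system given by
\begin{gather*}
  m_0(X) = \sum\lambda^{-n}X_n^2, \quad a_0(X) = \sum\lambda^nX_n^2, \\
  b_0(X,X,Y) = \sum\lambda^n(X_n+\varepsilon X_{n-1})(X_nY_{n-1}-X_{n-1}Y_n), \quad \varepsilon := e^{-\lambda^2/2}.
\end{gather*}
Since $\sup_n|Y_n|\leq\langle Y\rangle$, its constant $\beta$ depends only on $\lambda$.
Its equations are \eqref{E:Model} for $0\leq n<N$.

For a two-sided sequence let $\|X\|^2:=\sum_j\lambda^jX_j^2$ and $X^{(n)}_j:=X_{n+j}$.
Then $\|X\|=\lambda^{n/2}\|X^{(n)}\|$, and \eqref{E:Model} is invariant under this shift combined with a rescaling of time by $\lambda^{2n}$.
Let $\mathcal{K}$ be the set of sequences with
\begin{align*}
  \sum_{j\leq-2}\lambda^jX_j^2 \leq 1, \quad 3\leq X_{-1}\leq4, \quad \frac14\leq X_0\leq\frac34, \quad \sum_{j\geq1}\lambda^jX_j^2 \leq \lambda^2\varepsilon^2.
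\end{align*}

\begin{lemma} \label{L:Step}
For sufficiently large $\lambda$ there are $R,\sigma_1>0$ with the following property.
Consider \eqref{E:Model} on an interval of indices that contains $-1,0,1$, with the other components equal to zero.
If $X(0)\in\mathcal{K}$, then there is $t_\ast\in[1/3,2]$ such that $\|X\|\leq R$ on $[0,t_\ast]$ and the ball of radius $\sigma_1$ about $X^{(1)}(t_\ast)$ is contained in $\mathcal{K}$.
\end{lemma}

\begin{proof}
In this proof $c$, $C$, and the constants in $O(\cdot)$ are independent of $\lambda$.
Put
\begin{align*}
  r := X_{-1}(0)-1\in[2,3], \quad \xi(t) := X_0(0)e^{rt}, \quad H(s) := s-\log(1+s).
\end{align*}
Since $H(2)<1$ and $H(3)>3/2$, the positive solution $r'$ of $H(r')=r/2$ lies in $[2+c,3-c]$.
The time $\bar t$ at which $\xi=1+r'$ lies in $[0.46,1.39]$.

Let $Z_-^2:=\sum_{j\leq-2}\lambda^jX_j^2$ and $Z_+^2:=\sum_{j\geq2}\lambda^jX_j^2$.
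Let $[0,t_\ast]\subset[0,2]$ be the maximal interval on which
\begin{align} \label{E:Boot}
  Z_-\leq2, \quad |X_{-1}|\leq5, \quad |X_0-\xi|\leq\lambda^{-1/2}, \quad |X_1|\leq\frac12, \quad Z_+\leq2\lambda\varepsilon.
\end{align}
These bounds control $\|X\|$, so the solution exists up to $t_\ast$.
We show that all of them, except the one for $X_1$, are strict on $[0,t_\ast]$.

For $j\leq-1$ we have $|X_j|\leq2\lambda^{-j/2}$.
Hence \eqref{E:Model} gives $\lambda^{j/2}|\dot X_j|\leq C\lambda^{3j/2+1}$ for $j\leq-2$, and $|\dot X_{-1}|\leq C/\lambda$.
Thus
\begin{align} \label{E:Past}
  Z_- \leq 1+C\lambda^{-2}, \quad X_{-1} = 1+r+O(\lambda^{-1}).
\end{align}

For $j\geq2$ we write $\dot X_j=\lambda^{2j}\{-(1-X_{j-1})X_j+f_j\}$.
Here $1-X_{j-1}\geq1/2$, and
\begin{align*}
  |f_2| \leq \varepsilon/4+2\lambda^{-1}Z_+^2, \quad |f_j| \leq 3\lambda^{1-j}Z_+^2 \quad (j\geq3).
\end{align*}
Therefore $|X_j|\leq|X_j(0)|+2\sup|f_j|$, and $Z_+\leq\frac32\lambda\varepsilon+C\lambda^2\varepsilon^2<2\lambda\varepsilon$.

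Next, $\dot X_1=\lambda^2\{(X_0-1)X_1+f_1\}$ with $c\varepsilon\leq f_1\leq C\varepsilon$, and $|X_1(0)|\leq\lambda^{1/2}\varepsilon$.
Let $\Phi(t):=\int_0^t(\xi-1)\,ds$.
This function has its minimum at the time $t_0$ where $\xi=1$, and $\Phi(t_0)\leq-c$.
With $\Psi(t):=\int_0^t(X_0-1)\,ds=\Phi(t)+O(\lambda^{-1/2})$ we have
\begin{align*}
  X_1(t) = e^{\lambda^2\Psi(t)}\Bigl\{X_1(0)+\lambda^2\int_0^tf_1(s)e^{-\lambda^2\Psi(s)}\,ds\Bigr\}.
\end{align*}
For $t\leq t_0$ this gives $|X_1|\leq\varepsilon e^{C\lambda^{3/2}}$.
For $t\geq t_0$ the integral term equals $\varepsilon\exp(-\lambda^2\Phi(t_0)+O(\lambda^{3/2}))$; the lower bound comes from $s\in[t_0-\lambda^{-1},t_0]$.
This term dominates $X_1(0)$.
Since $\Phi(t)-\Phi(t_0)=H(\xi(t)-1)/r$, we obtain
\begin{align} \label{E:X1}
  X_1(t) = \exp\Bigl\{\lambda^2\Bigl(\frac{H(\xi(t)-1)}{r}-\frac12\Bigr)+O(\lambda^{3/2})\Bigr\}, \quad t_0\leq t\leq t_\ast.
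\end{align}
In particular, $|X_1|\leq e^{-\lambda^2/4}$ while $\xi\leq2$.
When $\xi\geq2$ we have $\dot X_1\geq\lambda^2X_1/2>0$.
Hence $\int_0^{t_\ast}X_1^2\,dt\leq C\lambda^{-2}$.
The equation for $X_0$ and \eqref{E:Past} now give $|X_0-\xi|\leq C/\lambda$, which improves the third bound in \eqref{E:Boot}.

By \eqref{E:X1} we cannot have $t_\ast=2$.
So $X_1(t_\ast)=1/2$, and \eqref{E:X1} shows that $t_\ast=\bar t+O(\lambda^{-1/2})$.
It follows that $X_0(t_\ast)=1+r'+O(\lambda^{-1/2})\in[3+c,4-c]$.
Finally, for the shifted sequence $X^{(1)}(t_\ast)$, the two sums in the definition of $\mathcal{K}$ are at most $5/\lambda$ and $4\lambda\varepsilon^2$.
Thus all conditions in $\mathcal{K}$ hold with a margin depending only on $\lambda$.
\end{proof}

From now on $\lambda$ is fixed, and constants may depend on it but not on $N$.

\begin{lemma} \label{L:Blow}
There is $\sigma_\ast>0$ with the following property.
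Suppose that a system reduces to $\mathcal{S}_0$ with error $\sigma_\ast$, and write its elements as $u=(X,q)$.
If initially $X^{(1)}\in\mathcal{K}$ and $a_Q(q)\leq\lambda$, then there are times $0=t_1<t_2<\cdots$ such that
\begin{align} \label{E:Ind}
  X^{(n)}(t_n)\in\mathcal{K}, \quad a_Q(q(t_n))\leq\lambda^n \quad \text{for } 1\leq n<N.
\end{align}
Moreover, for $n+1<N$ we have $t_{n+1}-t_n\in[\lambda^{-2n}/3,2\lambda^{-2n}]$ and $a_0(X)+a_Q(q)\leq C\lambda^n$ on $[t_n,t_{n+1}]$.
\end{lemma}

\begin{proof}
Assume \eqref{E:Ind} for some $n$ with $n+1<N$.
Starting from $u(t_n)$, solve the direct sum of $\mathcal{S}_0$ and the linear system for the time $t_\ast\lambda^{-2n}$ given by Lemma \ref{L:Step}.
Along this solution $a_Q(q)$ does not increase, so the norm is at most $(R+1)\lambda^{n/2}$.
By Lemma \ref{L:Pert} with $\ell=\lambda^{-n}$, the true solution differs from it by at most $C\sigma_\ast\lambda^{n/2}$.
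If $C\sigma_\ast\leq\min\{\sigma_1,1\}$, then \eqref{E:Ind} holds for $n+1$ with $t_{n+1}:=t_n+t_\ast\lambda^{-2n}$.
\end{proof}

\subsection{A chain of tops}
Now consider sequences $w=(w_n)$ of vectors $w_n=(w_{n,1},w_{n,2},w_{n,3})\in\R^3$, indexed by the integers $0\leq n\leq N$, with $w_{-1}:=0$.
Put $|w|_1^2:=\sum\lambda^n|w_n|^2$ and $\mu:=1+\lambda^{-1}$.
For $0<\kappa<1<K$ let $\mathcal{S}_1$ be the system on $\{|w|_1<\infty\}$ given by
\begin{align} \label{E:Tops}
  \begin{aligned}
    m_1(w) &= \sum\lambda^{-n}|w_n|^2, \qquad b_1(w,w,w') = \sum\lambda^nw_{n,3}(w_n\times e_3)\cdot w_n', \\
    a_1(w) &= \sum\lambda^n\bigl\{\mu_nw_{n,2}^2+K(w_{n,1}-w_{n-1,2})^2 \\
    &\qquad\qquad +K\bigl(w_{n,3}-\kappa\mu(w_{n,2}+\varepsilon w_{n,1})\bigr)^2\bigr\}.
  \end{aligned}
\end{align}
Here $\mu_n:=\mu$ for $n<N$, and $\mu_N:=K$ if $N$ is finite.
Note that $a_1(w)\geq c|w|_1^2$ with $c$ independent of $\kappa$ and $K$.

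\begin{lemma} \label{L:Tops}
If $\kappa$ is small and then $K$ is large, $\mathcal{S}_1$ reduces to $\mathcal{S}_0$ with error $\sigma_\ast/2$, uniformly in $N$.
\end{lemma}

\begin{proof}
Define
\begin{align*}
  (\iota X)_n := \Bigl(\frac{X_{n-1}}{\kappa},\frac{X_n}{\kappa},\mu(X_n+\varepsilon X_{n-1})\Bigr), \quad (\pi w)_n := \frac{\kappa}{\mu}\Bigl(w_{n,2}+\frac{w_{n+1,1}}{\lambda}\Bigr).
\end{align*}
Then $\pi\iota X=X$, so each $w$ is uniquely of the form $\iota X+y$ with $y\in\ker\pi$.
All squares multiplied by $K$ in \eqref{E:Tops} vanish on $\iota X$.
Direct substitution shows that, on the range of $\iota$,
\begin{align*}
  \kappa^2\mu^{-1}(m_1,a_1,b_1) = \bigl((1+O(\kappa^2))m_0,\,a_0,\,b_0\bigr).
\end{align*}

Let $y\in\ker\pi$.
Only the third components contribute to $m_1(\iota X,y)$, so this quantity is at most $C\kappa\|\iota X\|_{m_1}\|y\|_{m_1}$ in absolute value.
The relations $\pi y=0$ and the squares multiplied by $K$ together control all components of $y$.
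Hence $|y|_1\leq CK^{-1/2}\|y\|_{a_1}$, and
\begin{align*}
  |a_1(\iota X,y)| \leq CK^{-1/2}\|\iota X\|_{a_1}\|y\|_{a_1}.
\end{align*}
Finally,
\begin{align} \label{E:b1}
  |b_1(w,w',w'')| \leq C|w|_1|w'|_1\sup_n|w''_n|, \quad \sup_n|w_n''| \leq \|w''\|_{m_1}^{1/2}|w''|_1^{1/2}.
\end{align}
So each term of $b_1$ with an argument in $\ker\pi$ gains a factor $K^{-1/4}$.
The lemma follows with $Q=\ker\pi$.
\end{proof}

We fix such $\kappa$ and $K$.

\section{Surface flows on a narrow belt} \label{S:Belt}
Let $B$ and $B'$ be two closed balls, either disjoint or equal.
Let $U$ and $U'$ be rigid rotation fields about their centers, with $U=U'$ if $B=B'$.
Let $\gamma(s)$ be a smooth embedded closed curve, parametrized by arclength.
We assume that it meets the balls only at two points $p=\gamma(s_0)\in\partial B$ and $p'=\gamma(s_0')\in\partial B'$, and that it is straight near them.
Take a smooth positive function $f(s)$, constant near $s_0$ and near $s_0'$, and set
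\begin{align} \label{E:Lambda}
  \Lambda(U,U') := f(s_0)\,U(p)\cdot\gamma'(s_0)-f(s_0')\,U'(p')\cdot\gamma'(s_0').
\end{align}

Choose an orthonormal normal frame $(\nu_1,\nu_2)$ along $\gamma$ which is constant near $s_0$ and $s_0'$, and such that $\nu_2$ is the outward normal of the ball at $p$ and at $p'$.
Let $(c_1,c_2)$ be a smooth closed convex curve of length one in the upper half-plane, parametrized by arclength and equal to $(\theta,0)$ for $|\theta|\leq1/10$.
For small $\rho>0$ consider the torus
\begin{align*}
  (s,\theta) \mapsto \gamma(s)+\rho f(s)\{c_1(\theta/\rho)\nu_1(s)+c_2(\theta/\rho)\nu_2(s)\}, \quad \theta\in\R/\rho\mathbb{Z}.
\end{align*}

Near $p$ this torus contains a piece of the tangent plane of $B$.
In Cartesian coordinates centered at $p$, write this plane as $x_3=0$ and $\partial B$ as $x_3=-\phi(\varrho)$, where $\varrho=|(x_1,x_2)|$.
Let $\zeta$ be a smooth nonincreasing function which equals one exactly on $[0,1/20]$ and vanishes on $[1/12,\infty)$.
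We replace the flat piece by
\begin{align} \label{E:Dimple}
  x_3 = -\zeta\Bigl(\frac{\varrho}{\rho f(s_0)}\Bigr)\phi(\varrho),
\end{align}
and do the same near $p'$.
The resulting smooth torus $\Sigma_\rho$ is called a \emph{belt}.
It meets the balls exactly in the closures of two open spherical caps $O$ and $O'$, which we call its \emph{windows}.
Define
\begin{align*}
  \mathcal{Q}_\rho(U,U') := \min\int_{\Sigma_\rho}|D_{\Sigma_\rho}(v)|^2\,d\mathcal{H}^2,
\end{align*}
where $v$ ranges over the tangential solenoidal $H^1$ fields with $v=U$ on $O$ and $v=U'$ on $O'$.
Such fields exist, as one sees by cutting off the stream functions of $U$ and $U'$.
By \eqref{E:KornS} the minimizer is unique and linear in $(U,U')$.
Thus $\mathcal{Q}_\rho$ is a nonnegative quadratic form.

\begin{lemma} \label{L:Belt}
There are numbers $k_\rho>0$ such that $\mathcal{Q}_\rho/k_\rho\to\Lambda^2$ as $\rho\to0$, provided that $\Lambda\not\equiv0$.
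\end{lemma}

\begin{proof}
In the coordinates $(s,\theta)$ the metric $G$ of $\Sigma_\rho$ is $\mathrm{diag}(1,f^2)+O(\rho)$, and its first derivatives are bounded uniformly in $\rho$.
The modification \eqref{E:Dimple} changes $G$ by $O(\rho^2)$ and its derivatives by $O(\rho)$.
For a closed form $d\psi$, the field
\begin{align*}
  v = (\det G)^{-1/2}(\partial_\theta\psi,-\partial_s\psi)
\end{align*}
is solenoidal, and its strain rate is bounded by $C(|\partial\psi|+|\partial^2\psi|)$.

First let $\Lambda(U,U')=0$, with $(U,U')$ of unit size.
Let $\psi_0$ be a stream function of $U$ on $\partial B$, written in the coordinates $(s,\theta)$ by projection along $\nu_2$.
Define $\psi_0'$ in the same way from $U'$.
These functions are bounded in $C^2$.
The condition $\Lambda=0$ says that $\partial_\theta\psi_0(s_0,0)$ and $\partial_\theta\psi_0'(s_0',0)$ have a common value $\alpha$.
Choose a periodic function $\psi_1(s)$, bounded in $C^2$, whose derivative is $\partial_s\psi_0(s_0,0)$ near $s_0$ and $\partial_s\psi_0'(s_0',0)$ near $s_0'$.
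To $\alpha\theta+\psi_1(s)$ we add the first order Taylor remainders of $\psi_0$ and $\psi_0'$, multiplied by the cut-off functions in \eqref{E:Dimple}.
The result $\psi$ has uniformly bounded first and second derivatives, and it gives an admissible field.
Since the area of $\Sigma_\rho$ is $O(\rho)$, we get $\mathcal{Q}_\rho(U,U')\leq C\rho$.

Next suppose that $\mathcal{Q}_\rho(U,U')\to0$ along a sequence $\rho\to0$, with $(U,U')$ fixed.
Dilate the part $|s-s_0|<\rho$ of the belt by $1/\rho$.
The strain integral is invariant, and the metric converges in $C^1$ to that of a flat cylinder.
On the dilated window, which is a fixed disc, the components of the minimizer converge to the constant components of $U(p)$.
By Korn's inequality on the cylinder they converge to these constants in $H^1$ on the whole dilated part.
Hence the flux through a cross-section, divided by $\rho$, tends to $f(s_0)U(p)\cdot\gamma'(s_0)$.
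The same argument applies at $p'$.
Since the flux does not depend on the cross-section, $\Lambda(U,U')=0$.

Fix a pair with $\Lambda=1$, and let $k_\rho$ be the value of $\mathcal{Q}_\rho$ there.
We have shown that $k_\rho\geq c>0$ for small $\rho$.
The triangle inequality for $\mathcal{Q}_\rho^{1/2}$ gives $\mathcal{Q}_\rho^{1/2}=k_\rho^{1/2}|\Lambda|+O(\rho^{1/2})$ on bounded sets, which proves the lemma.
\end{proof}

\section{Thin-film limit over infinitely many scales} \label{S:TF}

\subsection{Construction of the domain}
For the integers $0\leq n\leq N$ let $B_n$ be the ball of radius $\lambda^{-n}$ centered at $x_n:=3\lambda^{-n}e_1$.
To a vector $w_n$ we associate the rotation
\begin{align*}
  U_n(x) := \lambda^{2n}w_n\times(x-x_n).
\end{align*}

Each square in $a_1$ is a positive multiple of the square of a form \eqref{E:Lambda} for one ball or two consecutive balls.
Indeed, for unit vectors $\alpha\perp\nu$ we have $(w\times\nu)\cdot(\alpha\times\nu)=w\cdot\alpha$.
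So any component of $w_n$ can be read at any point of a great circle of $\partial B_n$, and the values of $f$ give arbitrary positive weights.
For a square involving one ball, we use two such points with opposite signs.

Up to dilation by powers of $\lambda$ there are four kinds of squares, one of which is $w_{0,1}^2$.
We choose four curves for them, with different contact points, whose images in the three-manifold $(\R^3\setminus\{0\})/\lambda^{\mathbb{Z}}$ are embedded and disjoint and avoid the balls except at the contact points.
This is possible by general position.
For small $\rho$, dilation then provides mutually disjoint belts, one for each square in $a_1$.

Let $c_0:=8\pi/15$, so that $\int_{|x|<1}|w\times x|^2\,dx=c_0|w|^2$.
By Lemma \ref{L:Belt} we can assign to each belt a number $g>0$, taking only finitely many values, such that
\begin{align*}
  a_2(w) := \frac{2}{c_0}\sum_{\text{belts}}g\lambda^{-n}\mathcal{Q}_\rho
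\end{align*}
differs from $a_1(w)$ by $o(1)|w|_1^2$ as $\rho\to0$.
Here $n$ is the index of the corresponding term in \eqref{E:Tops}.
We fix $\rho$ so small that $\mathcal{S}_2:=(m_1,a_2,b_1)$ reduces to $\mathcal{S}_0$ with error $3\sigma_\ast/4$.
From now on constants may depend on these choices, but not on $\eta$ or $N$.

On the inner side of each belt of level $n$ we place the film $F=\{0<z<g\lambda^{-n}\eta\}$.
The interior of the union of the closed balls and the closed films is connected through the windows.
Away from the origin, its boundary is singular only on the rims of the windows.

We smooth the rims as follows, at unit scale.
Near a rim use the coordinates $\varrho$ and $\xi:=x_3+\phi(\varrho)$ from \eqref{E:Dimple}.
The wall between the ball and the film is the cusp
\begin{align*}
  \{\varrho\geq\varrho_0,\ 0\leq\xi\leq\chi(\varrho)\},
\end{align*}
where $\chi$ is positive and increasing for $\varrho>\varrho_0$.
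For a small $\vartheta>0$ we replace it by a subset
\begin{align*}
  \{\varrho\geq\varrho_0+\vartheta,\ \xi_-(\varrho)\leq\xi\leq\xi_+(\varrho)\}
\end{align*}
with smooth boundary.
We take $\xi_-$ nonincreasing, $\xi_+$ nondecreasing, and $(\xi_-,\xi_+)=(0,\chi)$ for $\varrho\geq\varrho_0+2\vartheta$.
The removed part $\mathcal{G}$ of the wall is added to the fluid.
We do this by dilation at every level and call the resulting set $\widetilde\Omega$.
The number $\vartheta=\vartheta(\eta)$ will be chosen in Lemma \ref{L:J}, and we always require $\vartheta\leq\eta^{13}$.

Finally, we stretch the whole configuration:
\begin{align*}
  \Omega := S\widetilde\Omega, \quad S := I_3+\delta e_3\otimes e_3, \quad \delta := \eta^{11/20}.
\end{align*}
For $u\in\mathcal{V}(\Omega)$ let $\tilde u(x):=S^{-1}u(Sx)$.
Then $\tilde u\in\mathcal{V}(\widetilde\Omega)$, and $D(u)\circ S=D(\tilde u)+O(\delta)|\nabla\tilde u|$.
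We define $w(u)$ by requiring that $U_n$ be the $L^2(B_n)$-projection of $\tilde u$ onto the rotations about $x_n$.
Since this projection annihilates constants, Poincar\'e's inequality gives $|w(u)|_1\leq C\|\nabla u\|_{L^2(\Omega)}<\infty$.

\subsection{Estimates on one cell}
A \emph{cell} $\mathcal{C}$ is the union of a film $F$, its windows, the one or two balls that it touches, and the sets $\mathcal{G}$ at its rims.
The cells cover $\widetilde\Omega$ with bounded overlap.
The scaling $u\mapsto\lambda^{-n}u(\lambda^{-n}\cdot)$ takes a cell of level $n$ to one of finitely many cells of unit size, and it only shifts the index of $w$.
In this subsection we work at unit scale.
We write $|w|$ for the size of the vectors $w_n(u)$ of the cell, and
\begin{align*}
  e := \eta^{-1/2}\|D(u)\|_{L^2(S\mathcal{C})}.
\end{align*}

\begin{lemma} \label{L:Cell}
For small $\eta$, every $u\in\mathcal{V}(\Omega)$, and each ball $B_n$ of the cell,
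\begin{align}
  \|\tilde u-U_n\|_{H^1(B_n)}+\|\tilde u\|_{H^1(F)} &\leq C\eta^{1/2}(e+|w|), \label{E:CellH1} \\
  \|u\|_{L^6(S\mathcal{C})} &\leq C(\eta^{1/6}e+|w|). \label{E:CellL6}
\end{align}
\end{lemma}

\begin{proof}
The field $\tilde u$ is tangent to a fixed open part of $\partial B_n$, and the only rigid motions with this property are the rotations about $x_n$.
Korn's inequality thus gives
\begin{align*}
  \|\tilde u-U_n\|_{H^1(B_n)} \leq C\|D(\tilde u)\|_{L^2(B_n)} \leq C\bigl(\eta^{1/2}e+\delta\|\nabla\tilde u\|_{L^2(B_n)}\bigr).
\end{align*}
Since $\delta\leq\eta^{1/2}$, the bound on $B_n$ follows.
On a window the traces of $\tilde u$ from $B_n$ and from $F$ agree.
So Lemma \ref{L:KornF} gives the bound on $F$, after the term $\delta\|\nabla\tilde u\|_{L^2(F)}$ is absorbed.
By \eqref{E:SobF} and the Sobolev inequality on the balls, \eqref{E:CellL6} holds on the balls and on the film.

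It remains to treat $\mathcal{G}$, for which we use the classical representation of a field by its strain rate on a cone.
By the monotonicity of $\xi_\pm$, for each point of $\mathcal{G}$ one of the two quadrants in which $\varrho$ decreases does not meet the wall.
Hence each $x\in S\mathcal{G}$ is the vertex of a cone in $S\mathcal{C}$ of fixed aperture and height $c\eta$.
For a direction $\omega$ of this cone,
\begin{align*}
  u(x)\cdot\omega = u(x+r\omega)\cdot\omega-\int_0^r\omega\cdot D(u)(x+r'\omega)\omega\,dr'.
\end{align*}
We multiply by $\omega$ and average over the cone to get, for almost every $x$,
\begin{align*}
  |u(x)| \leq C\int_{S\mathcal{C}}\frac{|D(u)(x')|}{|x-x'|^2}\,dx'+C\eta^{-3/2}\|u\|_{L^2(S\mathcal{C})}.
\end{align*}
The Hardy--Littlewood--Sobolev inequality and $|\mathcal{G}|\leq C\eta^{13}$ give
\begin{align*}
  \|u\|_{L^6(S\mathcal{G})} \leq C\eta^{1/2}\bigl(e+\|u\|_{L^6(S\mathcal{C})}\bigr).
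\end{align*}
The last term is absorbed.
\end{proof}

\begin{lemma} \label{L:Lower}
For each $\sigma>0$, if $\eta$ is small then
\begin{align*}
  \eta^{-1}\|D(u)\|_{L^2(SF)}^2 \geq g\mathcal{Q}_\rho-\sigma(e^2+|w|^2), \quad u\in\mathcal{V}(\Omega),
\end{align*}
where $\mathcal{Q}_\rho$ is evaluated at the rotations given by $w(u)$.
\end{lemma}

\begin{proof}
Otherwise the inequality fails along a sequence $\eta\to0$ with $e^2+|w|^2=1$.
Let $\Sigma$ be the belt and $v_\eta:=PM\tilde u$.
By \eqref{E:Ave} and \eqref{E:CellH1} we may assume that $w$ converges and that $v_\eta\to v$ weakly in $H^1(\Sigma)$.
The same estimates and the trace theorem on the balls show that $v$ equals the limiting rotations on the windows.

Let $\varphi\in C^\infty(\Sigma)$ be supported away from the closed windows.
For small $\eta$, both faces of $F$ over its support belong to $\partial\widetilde\Omega$.
Hence $\int_F\tilde u\cdot\nabla\bar\varphi\,dx=0$.
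Dividing by $\eta$ and using \eqref{E:Ave}, we get $\int_\Sigma v\cdot\nabla_\Sigma\varphi\,d\mathcal{H}^2=0$.
Rotations are solenoidal on the windows and $v\in H^1(\Sigma)$, so $\dv_\Sigma v=0$ on all of $\Sigma$.
Thus $v$ is admissible in the definition of $\mathcal{Q}_\rho$.

By Jensen's inequality, \eqref{E:Ave}, and \eqref{E:CellH1},
\begin{align*}
  \eta^{-1}\|D(u)\|_{L^2(SF)}^2 \geq g\|PM(D(\tilde u))P\|_{L^2(\Sigma)}^2-o(1) = g\|D_\Sigma(v_\eta)\|_{L^2(\Sigma)}^2-o(1).
\end{align*}
Weak lower semicontinuity now gives a contradiction.
\end{proof}

Given $w$, let $J^0w$ be the field that equals $U_n$ on each $B_n$ and $Ev$ on each film, where $v$ is the minimizer defining $\mathcal{Q}_\rho$.
Its traces agree on the windows, but it is not defined on the sets $\mathcal{G}$.

\begin{lemma} \label{L:J}
The number $\vartheta(\eta)$ can be chosen so that there is a linear map $J$ from $\{|w|_1<\infty\}$ to $\mathcal{V}(\Omega)$ with $w(Jw)=w$ and the following properties.
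The field $\widetilde{Jw}$ vanishes on the sets $\mathcal{G}$.
On each cell it depends only on the vectors $w_n$ of that cell.
At unit scale it differs from $J^0w$ by at most $C\eta^2|w|$ in $H^1$ of the balls and of the film.
\end{lemma}

\begin{proof}
By linearity and scaling it suffices to treat finitely many fields $J^0w$, each with a single nonzero entry $w_{n,i}$.
Such a field is supported in $B_n$ and the adjacent films, and it is tangent to the whole boundary of each of them.

Fix $\eta$.
We first truncate the magnitude of the field at a large level.
Then we multiply it by a scalar cut-off function that vanishes near the rims.
Since circles have zero $H^1$-capacity in $\R^3$, these operations can be made to change the field arbitrarily little in $H^1$.
They preserve tangency and the agreement of the traces.

On $B_n$ and on each film the new divergence is small in $L^2$ and has mean zero.
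We remove it by fields in $H_0^1$ of these sets, using the Bogovski\u{\i} operator \cite[Theorem III.3.1]{Ga11}.
We then restore the value of $w_n$ by adding a small solenoidal field with compact support in $B_n$.
The total change can be made smaller than $\eta^2$ in $H^1$.

The resulting field has zero trace on the balls and on the belts near the rims.
So, if $\vartheta$ is small enough, its extension by zero to the sets $\mathcal{G}$ belongs to $\mathcal{V}(\widetilde\Omega)$.
The sum of the dilated fields converges in $H^1$ when $|w|_1<\infty$.
\end{proof}

\subsection{Approximation of the bilinear and trilinear forms}
On $\mathcal{V}(\Omega)$ we define
\begin{gather*}
  m(u,v) := \frac{1}{c_0}\int_\Omega u\cdot v\,dx, \quad a(u,v) := \frac{2}{c_0\eta}\int_\Omega D(u):D(v)\,dx, \\
  b(u,v,\varphi) := -\frac{1}{c_0\delta}\int_\Omega u\otimes v:D(\varphi)\,dx.
\end{gather*}

\begin{lemma} \label{L:Limit}
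For small $\eta$ the inequality \eqref{E:KS} holds with a constant independent of $N$, and $\mathcal{S}_\eta:=(\mathcal{V}(\Omega),m,a,b)$ is a system.
It reduces to $\mathcal{S}_2$ with an error that tends to zero as $\eta\to0$, uniformly in $N$.
\end{lemma}

\begin{proof}
All terms $o(1)$ below are uniform in $N$.
We rescale Lemma \ref{L:Lower} and sum over the cells.
Since $c|w|_1^2\leq a_2(w)<\infty$, we obtain
\begin{align} \label{E:Low}
  a(u) \geq (1-o(1))\,a_2(w(u)), \quad u\in\mathcal{V}(\Omega).
\end{align}
Let $Q:=\{q\in\mathcal{V}(\Omega)\mid w(q)=0\}$.
The norms $\|u\|_{L^6}$ and $\|D(u)\|_{L^2}$ scale in the same way.
Hence \eqref{E:CellL6} and \eqref{E:Low} give
\begin{align} \label{E:L6}
  \sum_{\mathcal{C}}\|u\|_{L^6(S\mathcal{C})}^2 \leq Ca(u), \quad \sum_{\mathcal{C}}\|q\|_{L^6(S\mathcal{C})}^2 \leq C\eta^{1/3}a(q) \quad (q\in Q).
\end{align}
The same bounds hold for the squares of the norms in $L^6(\Omega)$.

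For fixed $\eta$, the domain is covered with bounded overlap by dilates of finitely many Lipschitz sets, each meeting a bounded number of cells.
We apply Korn's inequality on these sets.
At level $n$ the lower order term is $\lambda^n\|u\|_{L^2}\leq C\|u\|_{L^6}$, so \eqref{E:L6} proves \eqref{E:KS}.

Integration by parts gives
\begin{align} \label{E:bAlt}
  b(u,v,\varphi) = \frac{1}{c_0\delta}\int_\Omega\{D(u)v+D(v)u\}\cdot\varphi\,dx,
\end{align}
and $b(u,u,\varphi)=(c_0\delta)^{-1}\int_\Omega(u\cdot\nabla)u\cdot\varphi\,dx$.
The origin does not contribute, since a cut-off at distance $r$ from it produces an error $O(r^{1/2})$ for fields in $L^6$.
By \eqref{E:L6} and \eqref{E:bAlt},
\begin{align} \label{E:bBd}
  |b(u,v,\varphi)| \leq C\eta^{-1/20}\|u\|_a\|v\|_a\|\varphi\|_{L^2}^{1/2}\|\varphi\|_{L^6}^{1/2},
\end{align}
where we used $\eta^{1/2}/\delta=\eta^{-1/20}$.
Thus $\mathcal{S}_\eta$ is a system.

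We identify $u=Jw+q$ with $(w,q)$, where $w=w(u)$ and $q\in Q$.
On $Q$ we use the restrictions of $m$ and $a$.
Let us compare the three forms in turn.

\emph{The form $a$.}
At unit scale, $D(Jw)$ is $O(\delta)|w|$ in $L^2$ of a stretched ball, and $\delta^2/\eta\to0$.
On the films we use Lemma \ref{L:Ext}.
This gives $a(Jw)=(1+o(1))a_2(w)$.
By \eqref{E:Low} we have $a(Jw+\tau q)\geq(1-o(1))a_2(w)$ for all $\tau\in\R$.
The discriminant of this quadratic inequality gives
\begin{align*}
  a(Jw,q)^2 \leq o(1)\,a_2(w)a(q).
\end{align*}

\emph{The form $m$.}
At unit scale, $Jw$ is $O(\eta^{1/2})|w|$ in $L^2$ of a stretched film.
On a ball, $\tilde q$ is orthogonal to $U_n$, and $S=I_3+O(\delta)$.
Summing over the cells, we get
\begin{align*}
  m(Jw) = (1+o(1))m_1(w), \quad m(Jw,q)^2 \leq o(1)\,m_1(w)m(q).
\end{align*}

\emph{Terms of $b$ containing $q\in Q$.}
By \eqref{E:L6} and \eqref{E:bBd},
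\begin{align*}
  |b(u,v,q)| \leq C\eta^{1/12-1/20}\|u\|_a\|v\|_a\langle q\rangle.
\end{align*}
The norm $\|D(Jw)\|_{L^{3/2}(S\mathcal{C})}$ is invariant under the scaling, and it is at most $C\eta^{1/2}\sup_n|w_n|$.
Hence the definition of $b$, H\"older's inequality on each cell, and \eqref{E:L6} give
\begin{align*}
  |b(q,u,Jw)| \leq C\eta^{1/6-1/20}\|q\|_a\|u\|_a\sup_n|w_n|.
\end{align*}
In view of \eqref{E:b1}, both errors are of the required form and tend to zero.

\emph{The main term of $b$.}
We compute $b(Jw,Jw,Jw')$ at unit scale.
By \eqref{E:SobF} and Lemma \ref{L:Ext}, a film contributes $O(\eta/\delta)|w|^2|w'|$.
Consider a stretched ball $SB$, translated so that its center is the origin.
Up to the error in Lemma \ref{L:J}, the fields on it are
\begin{align*}
  L = SAS^{-1}x, \quad L' = SA'S^{-1}x, \quad\text{where}\quad Ax = w_n\times x, \quad A'x = w_n'\times x.
\end{align*}
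They are solenoidal and tangent to $\partial(SB)$.
Since $A^2=w_n\otimes w_n-|w_n|^2I_3$, we have
\begin{align*}
  (L\cdot\nabla)L = SA^2S^{-1}x = A^2x+\delta w_{n,3}(w_n\times e_3)\times x+O(\delta^2)|w_n|^2.
\end{align*}
The field $A^2x$ is a gradient, so it is orthogonal to $L'$.
Therefore
\begin{align*}
  -\int_{SB}L\otimes L:D(L')\,dx &= \int_{SB}(L\cdot\nabla)L\cdot L'\,dx \\
  &= c_0\delta\,w_{n,3}(w_n\times e_3)\cdot w_n'+O(\delta^2)|w_n|^2|w_n'|.
\end{align*}
After polarization, rescaling, and summation, we find
\begin{align*}
  |b(Jw,Jw',Jw'')-b_1(w,w',w'')| \leq C(\delta+\eta/\delta)|w|_1|w'|_1\sup_n|w_n''|.
\end{align*}
Since $\delta+\eta/\delta\to0$, this completes the proof.
\end{proof}

\subsection{Proofs of the main results}
By Lemma \ref{L:Limit} we can fix $\eta$ so that $\mathcal{S}_\eta$ reduces to $\mathcal{S}_0$ with error $\sigma_\ast$ for every $N$.
The component of $v\in\mathcal{V}(\Omega)$ in the dyadic model is $X=\pi w(v)$.
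Moreover, $v$ solves $\mathcal{S}_\eta$ if and only if
\begin{align} \label{E:Resc}
  u(t) := \frac{\eta}{\delta}v(\eta t)
\end{align}
is a strong solution to \eqref{E:NS}.

\begin{proof}[Proof of Theorem \ref{T:Main}]
Take $N=\infty$.
Statement (a) follows from the construction and Lemma \ref{L:Limit}.
Let $\mathcal{U}$ consist of the fields $(\eta/\delta)v$ such that $v=(X,q)$ has $X^{(1)}$ in the interior of $\mathcal{K}$ and $a_Q(q)<\lambda$.
This set is open.
It contains $(\eta/\delta)J\iota X$ for $X=(7/2,1/2,0,0,\dots)$, and this field vanishes near the origin.

To prove (b), we approximate this field in $\mathcal{V}(\Omega)$.
A partition of unity and the Bogovski\u{\i} operator split it into finitely many elements of $\mathcal{V}(\Omega)$, each supported in a small coordinate patch away from the origin.
In an interior patch we mollify.
In a boundary patch we flatten the boundary by a Piola transform, extend the tangential components evenly and the normal component oddly, and mollify with a radial kernel.
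The resulting fields are smooth, solenoidal, and tangent to the boundary, and they converge in $H^1$.
Since $\mathcal{U}$ is open, (b) follows.

Let $u_0\in\mathcal{U}$, and apply Lemma \ref{L:Blow} to the corresponding solution $v$.
The times $t_n$ increase to a finite limit $T'$, and $T'-t_n$ is comparable to $\lambda^{-2n}$.
Since $X_n(t_n)\geq1/4$, we have $a(v(t_n))\geq c\lambda^n$.
Thus $T'$ is the lifespan of $v$.
On $[t_n,t_{n+1}]$,
\begin{align*}
  a(v(t)) \leq C\lambda^n \leq C(T'-t)^{-1/2}.
\end{align*}
The reverse bound follows from Lemma \ref{L:Pert}\,(i).
By \eqref{E:Resc} we obtain (c) with $T=T'/\eta$.

Finally, $X_n(t_n)\geq1/4$ and the definition of $\pi$ give $|w_n|+|w_{n+1}|\geq c$ at that time.
Hence the integral of $|v(t_n)|^2$ over $S(B_n\cup B_{n+1})$ is at least $c\lambda^{-n}$.
This proves (d), with the times $t_n/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Smooth}]
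Let $\Omega_N$ be the domain constructed above for a finite $N$.
It is smooth, and it agrees with $\Omega$ outside a ball of radius $C\lambda^{-N}$.
By Lemma \ref{L:Limit} it satisfies \eqref{E:KS} uniformly in $N$.

Let $u_0\in\mathcal{U}$ vanish near the origin.
For large $N$ it belongs to $\mathcal{V}(\Omega_N)$.
Since $J$, $\iota$, and $\pi$ are local, its components $(X,q)$ are then the same as in $\Omega$.
So Lemma \ref{L:Blow} applies and gives $X_{N-1}(t_{N-1})\geq1/4$ with $t_{N-1}\leq C$.
Hence $a(v(t_{N-1}))\geq c\lambda^N$, and \eqref{E:Resc} completes the proof.
\end{proof}

\end{document}
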